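\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\St}{\mathrm{St}}

\begin{document}
\title[Vanishing Below the Rank]{Vanishing Below the Rank for $p$-adic Banach
Representations in Arbitrary Weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an almost simple group of rank $r$ over a $p$-adic field, and let
$V$ be an algebraic representation of $G$ without invariant vectors. The local
approach to invariant norms rests on $p$-adic estimates for complexes of compact
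inductions, and such estimates usually require a small weight. We prove that the
$p$-adically completed chain complex of the Bruhat--Tits building with
coefficients in $V$ is exact below degree $r$, for all $p$ and all weights. We
deduce that $H^j(G,V\otimes\Pi)=0$ for $j<r$ and every unitary $p$-adic Banach
representation $\Pi$, admissible or not. This is a $p$-adic counterpart of the
theorem of Garland and Casselman. It also holds for cocompact lattices, for
$S$-arithmetic groups, and for representations of small exponential growth.
Applications include an extension theorem for invariant norms, and a form of
Ihara's lemma at $p$ which is uniform in the level.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction, Notation and Main Results}

\subsection{Introduction}

Let $F$ be a finite extension of $\Q_p$. The conjecture of Breuil and Schneider
\cite{BS} predicts when certain locally algebraic representations $V\otimes\pi$
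of $GL_n(F)$ carry an invariant norm. One way to study it is to resolve
$V\otimes\pi$ by compact inductions, and to ask whether the resolution stays
exact after $p$-adic completion.

For $GL_2(F)$ this was done by Breuil \cite{Br}, de Ieso \cite{dI} and Assaf
\cite{As}, who estimate the operator $T-a$ on the tree one sphere at a time. The
method limits the weight. For instance, \cite{As} reaches some weights
$k\le q^2/2$, where $q$ is the order of the residue field. In higher rank,
Gro{\ss}e-Kl\"onne \cite{GK} treats unramified principal series of $p$-small
weight over $\Q_p$. Global methods \cite{So,CEGGPS} produce further norms, but
give no estimates for the resolutions.

In this paper we treat the basic resolution in any rank, the chain complex of the
building with coefficients in $V$, with no condition on $p$, on $F$ or on the size
of the weight. This complex resolves $V$, and the corresponding cochain complex
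resolves the twisted Steinberg representation $V\otimes\St$. For $GL_2$ these are
the two constituents of the representation $\Pi_{\underline{k},a}$ of \cite{As} at
its points of reducibility.

It is elementary that a nontrivial irreducible $V$ has no invariant norm.
Equivalently, $H^0(G,V^\vee\otimes\Pi)=0$ for every unitary Banach representation
$\Pi$. We show that this vanishing continues in all degrees below the rank, and we
determine the cohomology in the degree equal to the rank.

For complex unitary representations, vanishing below the rank is due to Garland
\cite{Ga} and Casselman \cite{Ca}. See \cite{BaSa,BBBS} for recent extensions with
archimedean coefficients. For $p$-adic Banach spaces one can use neither
positivity nor averaging over compact open subgroups. Here Casselman and Wigner
\cite{CW} treated trivial coefficients, and Fust \cite{Fu} proved that admissible
unitary representations have finite-dimensional cohomology. We know of no earlier
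vanishing theorem in positive degree for arbitrary $\Pi$.

We do not prove the Breuil--Schneider conjecture, nor any new case of it for
principal series.

The proof has two parts. First we restrict to a minimal parabolic subgroup and
filter $V$ by weights. The graded pieces can have homology in low degrees, but we
show that the highest root subgroup acts trivially on it. Then we bring back the
action of $G$ to show that none of this homology survives.

The first part uses ideas from the theory of $\Sigma$-invariants. Proving
exactness by a chain map which lowers a height function is the method of Bieri and
Renz \cite{BR}. The connectivity of the height functions that occur here was
studied by Bux and Wortman \cite{BW} for Busemann functions, and by Schesler
\cite{Sc} for classical groups and large $p$. Apartments all of whose chambers are
opposite to a given one appear in \cite{Sc}. We use them in the building at
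infinity, where the field is infinite and no condition on $p$ is needed. The
treatment of the remaining weights is a form of Mautner's phenomenon. The second
part adapts the double complex of \cite{CW} to bounded cochains.

\subsection{Notation}

Let $F$ and $C$ be finite extensions of $\Q_p$, and let $\OO_C$ be the ring of
integers of $C$. Vector spaces are over $C$, and their norms are ultrametric.

Let $\mathbf{G}$ be a connected semisimple group over $F$ which is almost
$F$-simple, of $F$-rank $r\ge1$. Put $G=\mathbf{G}(F)$. We fix a nonzero
finite-dimensional algebraic representation $V$ of
$\mathrm{Res}_{F/\Q_p}\mathbf{G}$ over $C$ such that
\[
V^G=0.
\]
By complete reducibility, the dual $V^\vee$ satisfies the same condition.

Let $X$ be the Bruhat--Tits building of $G$, with its CAT(0) metric $d$ and a base
point $o$. We triangulate $X$ by its barycentric subdivision. When $\mathbf{G}$ is
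simply connected, the original triangulation may be used instead. In both cases
we orient the simplices in a $G$-invariant way. Let $X_j$ be the set of
$j$-simplices, and let $d(\sigma,\tau)$ be the distance between the barycenters of
$\sigma$ and $\tau$.

Choose norms $\|\cdot\|_\sigma$ on $V$ with $\|gv\|_{g\sigma}=\|v\|_\sigma$ for
$g\in G$. This is possible because the stabilizers $G_\sigma$ are compact. There
are finitely many orbits, so any two choices are uniformly equivalent. Put
\[
\CC_j(V)=\Bigl\{\sum_{\sigma\in X_j}v_\sigma[\sigma]\ \Big|\ v_\sigma\in V,\quad
\|v_\sigma\|_\sigma\to0\Bigr\},
\]
with the norm $\max_\sigma\|v_\sigma\|_\sigma$. This is a unitary Banach
representation of $G$, the completion of a finite sum of compact inductions
$ind_{G_\sigma}^GV$. The simplicial boundary $\partial$ is bounded, so we get a
complex $\CC_\bullet(V)$ in degrees $0,\dots,r$. Let
\[
Z(V)=\ker\bigl(\partial:\CC_r(V)\to\CC_{r-1}(V)\bigr).
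\]
A bounded operator $s:\CC_i(V)\to\CC_k(V)$ has matrix entries
$s_{\tau\sigma}\in\operatorname{End}(V)$. We measure them by the operator norm
from $\|\cdot\|_\sigma$ to $\|\cdot\|_\tau$.

\subsection{Main Results}

\begin{thm}\label{thm:complex}
The sequence
\[
0\to Z(V)\to\CC_r(V)\to\cdots\to\CC_1(V)\to\CC_0(V)\to0
\]
is exact, and $Z(V)\neq0$. Moreover, there are $\varepsilon,c>0$ and bounded
operators $s_i:\CC_i(V)\to\CC_{i+1}(V)$, for $0\le i<r$, such that
\begin{equation}\label{eq:homotopy}
\partial s_i+s_{i-1}\partial=1,\qquad
\|(s_i)_{\tau\sigma}\|\le c\,e^{-2\varepsilon d(\sigma,\tau)},
\end{equation}
where $s_{-1}=0$.
\end{thm}

The operators $s_i$ are not $G$-equivariant. Nevertheless, they control the
cohomology of $G$ and of many other groups.

\begin{defn}
A \emph{cocompact group over $G$} is a locally profinite (possibly discrete) group
$H$, with a continuous homomorphism $H\to G$, such that $H$ has finitely many
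orbits of simplices, and each stabilizer $H_\sigma$ is either compact, or discrete
of type $FP_\infty$.

A continuous Banach representation $\Pi$ of $H$ has \emph{growth at most
$\varepsilon$} if the operator norm of $g\in H$ on $\Pi$ is
$O(e^{\varepsilon d(o,go)})$.
\end{defn}

Closed cocompact subgroups of $G$ are examples. So are the $S$-arithmetic
subgroups of a form of $\mathbf{G}$ over a number field, when $F$ is the completion
at a place in $S$. Their stabilizers are of type $FP_\infty$ by \cite{BoSe}. All
group cohomology below is continuous cochain cohomology.

\begin{thm}\label{thm:cohomology}
There is $\varepsilon>0$, depending only on $G$ and $V$, with the following
property. Let $H$ be a cocompact group over $G$, and let $\Pi$ be a Banach
representation of $H$ of growth at most $\varepsilon$. Then
\[
H^j(H,V^\vee\otimes\Pi)=0\qquad\text{for all } j<r.
\]
If $\Pi$ is unitary, then $H^r(H,V^\vee\otimes\Pi)$ is isomorphic to the space
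$\Hom_H(Z(V),\Pi)$ of continuous equivariant maps.
\end{thm}

Taking $\Pi=Z(V)$ shows that the range $j<r$ is optimal. Taking $\Pi=V$ shows that
some condition on the growth is needed.

\begin{example}
Let $V$ be any nontrivial irreducible algebraic representation of $SL_n$, and let
$H$ be $SL_n(\Q_p)$ or $SL_n(\mathbb{Z}[1/p])$. Then $H^j(H,V\otimes\Pi)=0$ for
$j\le n-2$ and every unitary $\Pi$, for every prime $p$.
\end{example}

The first application says that in higher rank, finite-dimensional quotients put
no constraint on invariant norms.

\begin{cor}\label{cor:extension}
Let $r\ge2$, and let $0\to E'\to E\to V\to0$ be an exact sequence of locally
algebraic representations of $G$. Every equivariant map from $E'$ to a unitary
Banach representation extends uniquely to $E$. If $E$ has no nonzero
finite-dimensional subrepresentation, then every invariant norm on $E'$ extends to
an invariant norm on $E$.
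\end{cor}

For the second application, fix $\OO_C$-lattices $L_\sigma\subset V$ such that
$gL_\sigma=L_{g\sigma}$, and $L_\sigma\subseteq L_\tau$ whenever $\tau$ is a face
of $\sigma$. Any equivariant family can be rescaled, dimension by dimension, to
satisfy the second condition. For a subgroup $\Gamma\subset G$ and an
$\OO_C[\Gamma]$-module $B$, we get a complex
\[
S^j(\Gamma,B)=\Hom_{\OO_C[\Gamma]}\Bigl(\bigoplus_{\sigma\in X_j}L_\sigma,\ B\Bigr).
\]

\begin{cor}\label{cor:ihara}
There is an integer $m$, depending only on $G$ and $(L_\sigma)$, such that $p^m$
kills $H^j(S^\bullet(\Gamma,B))$ for all $j<r$, all torsion-free discrete subgroups
$\Gamma\subset G$, and all $p$-adically complete and separated $B$. If $B$ has no
$p$-torsion, then $p^m$ also kills the $p$-power torsion of
$H^r(S^\bullet(\Gamma,B))$.
\end{cor}

Suppose that $\mathbf{G}$ is simply connected, that $X$ has its original
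triangulation, and that $\Gamma$ is a congruence lattice coming from a definite
group. Then $S^j(\Gamma,\OO_C)$ is a sum of spaces of integral automorphic forms of
parahoric level, and the differential is the alternating sum of the degeneracy
maps. So Corollary \ref{cor:ihara} is a form of Ihara's lemma at $p$, with an error
independent of the level away from the given place.

The last application concerns the Steinberg representation.

\begin{cor}\label{cor:steinberg}
Let $V$ be absolutely irreducible. The resolution of $V\otimes\St$ by finitely
supported cochains on $X$ becomes, after completion, a resolution of the universal
unitary completion of $V\otimes\St$. This completion contains $V\otimes\St$.
\end{cor}

The existence of an invariant norm here is known: it is due to Sorensen \cite{So},
by a global argument. For the tree, see \cite{Te,Vi}. The need for integral
resolutions of $V\otimes\St$ in higher rank is pointed out by Gehrmann \cite{Ge}.

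\section{Preliminaries}

\subsection{The Bruhat--Tits Building}\label{sec:building}

We recall some standard facts; see \cite{AB,Ti2}. Let $\mathbf{T}$ be a maximal
$F$-split torus whose apartment $A$ contains $o$. Using $o$ as the origin, identify
$A$ with the Euclidean space $\fa=X_*(\mathbf{T})\otimes\mathbb{R}$. Let $P=MN$ be
a minimal parabolic subgroup of $G$, where $M$ is the centralizer of $\mathbf{T}$.
Let $\fa^+$ be the closed cone on which the roots of $N$ are nonnegative.

The group $P$ acts properly on $X$, with finitely many orbits of simplices. The
group $M$ acts on $A$ by translations, through a homomorphism $\nu:M\to\fa$, which
we extend to $P$ by $\nu(N)=0$. Each $N$-orbit in $X$ meets $A$ in one point. This
defines a $1$-Lipschitz retraction $\rho:X\to\fa$, with
\[
\rho(bx)=\rho(x)+\nu(b)\qquad(b\in P).
\]

The boundary of $X$ is the spherical building $\Delta$ of $G$, of dimension $r-1$.
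We give $\Delta$ its topology as a simplicial complex. For $x\in X$ and
$\eta\in\Delta$, let $[x,\eta)(t)$ be the point at distance $t$ from $x$ on the ray
from $x$ to $\eta$. It depends continuously on $(x,\eta,t)$, and
\begin{equation}\label{eq:rays}
d\bigl([x,\eta)(t),[y,\eta)(t)\bigr)\le d(x,y).
\end{equation}

Let $\fc$ and $\fc^-$ be the closed chambers of $\Delta$ given by $\fa^+$ and
$-\fa^+$. The group $P$ fixes $\fc$ pointwise, and $M$ fixes $\fc^-$. The set of
chambers is $G/P$, and we give this set its $p$-adic topology. The map
$n\mapsto n\fc^-$ is a homeomorphism from $N$ onto the set of chambers opposite to
$\fc$, which is open and dense. The group $G$ is transitive on ordered pairs of
opposite chambers.

The relative root system is irreducible. Let $\theta$ be its highest root, and let
$U\subseteq N$ be the corresponding root subgroup. Then $U$ is a nonzero vector
space over $F$, it is central in $N$, and $\theta>0$ on $\fa^+\setminus\{0\}$. Each
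$u\in U$ fixes a half-apartment $\{\theta\ge c_u\}$ of $A$. Since $u$ commutes with
$N$, it follows that
\begin{equation}\label{eq:fixed}
ux=x\qquad\text{for all }x\in X\text{ with }\theta(\rho(x))\ge c_u.
\end{equation}

\subsection{Weighted Chains}

Let $\xi$ be a linear form on $\fa$, of norm $\ell$, and put $h=\xi\circ\rho$. This
function is $N$-invariant and $\ell$-Lipschitz. Write $h(\sigma)$ for its value at
the barycenter of $\sigma$. Let $\CC^\xi_\bullet$ be the completion of the complex
of finite chains with coefficients in $C$, for the norm
\[
\Bigl\|\sum z_\sigma[\sigma]\Bigr\|=\max_\sigma|z_\sigma|\,e^{h(\sigma)}.
\]
The group $N$ acts on it by isometries. Let $\delta$ be the largest diameter of a
simplex.

\begin{lem}\label{lem:homotopy}
Let $Y$ be the $k$-skeleton of $X$. Let $K:Y\times[0,1]\to X$ be a continuous map,
and suppose that for some $l_1,l_2\in\mathbb{R}$ and all $x,t$,
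\[
K(x,0)=x,\qquad h(K(x,t))\le h(x)+l_1,\qquad h(K(x,1))\le h(x)-l_2.
\]
Then there are bounded maps $f:\CC_j^\xi\to\CC_j^\xi$ and
$D:\CC_j^\xi\to\CC_{j+1}^\xi$, for $j\le k$, with
\[
\partial f=f\partial,\qquad 1-f=\partial D+D\partial,\qquad
\|f\|\le e^{2\ell\delta-l_2}.
\]
If $K(x,1)=ux$ for some $u\in N$, we may take $f=u$.
\end{lem}

\begin{proof}
Apply cellular approximation to $K$, relative to $Y\times\{0\}$, and in the last
case also relative to $Y\times\{1\}$. We do this one cell at a time, in order of
dimension. For a closed cell $\kappa$, we take as target the smallest subcomplex of
$X$ containing $K(\kappa)$. The resulting cellular map sends $\kappa$ into that
subcomplex, all of whose points lie within distance $\delta$ of $K(\kappa)$.

On finite chains we obtain maps $f$ and $D$ with integer coefficients, satisfying
the two identities. A simplex $\tau$ occurring in $f[\sigma]$ has
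$h(\tau)\le h(\sigma)+2\ell\delta-l_2$. A simplex occurring in $D[\sigma]$ has
$h(\tau)\le h(\sigma)+2\ell\delta+l_1$. Integers have absolute value at most $1$,
so the ultrametric inequality gives
\[
\|f\|\le e^{2\ell\delta-l_2},\qquad\|D\|\le e^{2\ell\delta+l_1}.
\]
Hence both maps extend to the completions.
\end{proof}

Note that no bound on the length of the paths $K(x,\cdot)$ is required.

\section{Representations of the Minimal Parabolic Subgroup}

In this section we prove the following proposition.

\begin{prop}\label{prop:unipotent}
For every $u\in U$ and every $j<r$, the operator $(u-1)^{\dim V}$ is zero on
$H_j(\CC_\bullet(V))$.
\end{prop}

Homology always means cycles modulo boundaries, with no closure taken. We first
study the complexes $\CC^\xi_\bullet$, according to the sign of $\xi$ on $\fa^+$.

\subsection{Preparation}

For $\Omega\subseteq N$, let $\Delta(\Omega)$ be the subcomplex
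$\bigcup_{n\in\Omega}n\fc^-$ of $\Delta$.

\begin{lem}\label{lem:opposite}
Every compact subset of $N$ is contained in a compact subset $\Omega$ for which
$\Delta(\Omega)$ is $(r-2)$-connected.
\end{lem}

\begin{proof}
A finite intersection of dense open subsets of $G/P$ is nonempty. Hence some chamber
$\mathfrak{d}$ is opposite to every chamber of the apartment $\partial A$. Choose
$g\in G$ with $g\mathfrak{d}=\fc$ and $g\fc^-=\fc^-$. The apartment
$\Sigma=g\,\partial A$ contains $\fc^-$, and all of its chambers are opposite to
$\fc$.

The chamber of $\Sigma$ opposite to $\fc^-$ is $\mathfrak{e}=g\fc$. Let $N'$ be a
compact open subgroup of $gNg^{-1}$, and put
\[
Y=\bigcup_{n'\in N'}n'\Sigma.
\]
If $N'$ is small enough, all chambers of $Y$ are opposite to $\fc$. They form a
compact set, so $Y=\Delta(\Omega')$ for a compact $\Omega'\subset N$. The orbit
$N'\fc^-$ is open, because $\fc^-$ is opposite to $\mathfrak{e}$. Hence $\Omega'$
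is a neighbourhood of $1$.

The complex $Y$ is a union of apartments containing $\mathfrak{e}$, so the
Solomon--Tits argument applies to it. Namely, remove the interiors of the chambers
opposite to $\mathfrak{e}$. Every remaining point is joined to the barycenter of
$\mathfrak{e}$ by a unique geodesic. This geodesic lies in every apartment
containing both points, and avoids the removed interiors. So the remaining
subcomplex is contractible. As $Y$ is obtained from it by attaching $(r-1)$-cells,
$Y$ is $(r-2)$-connected.

Finally, any compact subset of $N$ lies in $t\Omega't^{-1}$ for some
$t\in\mathbf{T}(F)$, and $\Delta(t\Omega't^{-1})=tY$.
\end{proof}

Fix a finite set of representatives for the $P$-orbits of simplices. For each simplex
$\sigma$, choose $b_\sigma\in P$ such that $b_\sigma^{-1}\sigma$ is one of them.

\begin{lem}\label{lem:directions}
There are a compact set $\Omega\subset N$ and a continuous map $\gamma$ from the
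$(r-1)$-skeleton of $X$ to $\Delta$, such that
$\gamma(\sigma)\subseteq b_\sigma\Delta(\Omega)$ for every closed simplex $\sigma$
of this skeleton.
\end{lem}

\begin{proof}
By induction on $j\le r-1$, we construct $\gamma$ on the $j$-skeleton, together with
a compact set $\Omega_j$ such that
$\gamma(\sigma)\subseteq b_\sigma\Delta(\Omega_j)$ for $\sigma\in X_j$. For $j=0$,
take $\Omega_0=\{1\}$ and send $\sigma$ to any point of $b_\sigma\fc^-$.

Let $j\ge1$. If $\tau$ is a face of $\sigma$, then $b_\sigma^{-1}b_\tau$ carries one
of the representatives to a face of another. By properness, all these elements lie
in a fixed compact set $Q\subset P$. For $n,n'\in N$ and $m\in M$ we have
$nm\cdot n'\fc^-=n(mn'm^{-1})\fc^-$. Hence $Q\Delta(\Omega_{j-1})=\Delta(\Omega')$
for a compact $\Omega'$.

By Lemma \ref{lem:opposite}, choose a compact $\Omega_j\supseteq\Omega'$ with
$\Delta(\Omega_j)$ being $(r-2)$-connected. For $\sigma\in X_j$, the map $\gamma$
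sends the $(j-1)$-sphere $\partial\sigma$ into $b_\sigma\Delta(\Omega_j)$. Since
$j-1\le r-2$, it extends over $\sigma$ with values there. We conclude by taking
$\Omega=\bigcup_j\Omega_j$.
\end{proof}

\subsection{The case where $\xi$ is positive on $\fa^+\setminus\{0\}$}

\begin{lem}\label{lem:positive}
If $\xi>0$ on $\fa^+\setminus\{0\}$, then $H_j(\CC^\xi_\bullet)=0$ for $j<r$.
\end{lem}

\begin{proof}
Let $\alpha>0$ be the minimum of $\xi$ on the unit vectors of $\fa^+$. Take $\gamma$
and $\Omega$ as in Lemma \ref{lem:directions}, and let $x$ lie in a simplex $\sigma$
of dimension at most $r-1$. For some $n\in\Omega$ and some unit vector $a\in\fa^+$,
the point $\gamma(x)$ is the endpoint of the ray
\[
t\mapsto b_\sigma n\cdot(o-ta).
\]
This ray starts at $y=b_\sigma n\,o$, and the value of $h$ at time $t$ is
$h(y)-t\xi(a)$. The distance $d(x,y)=d(b_\sigma^{-1}x,no)$ is at most a constant
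$c_1$ independent of $x$, since $\Omega$ is compact. By (\ref{eq:rays}),
\[
h\bigl([x,\gamma(x))(t)\bigr)\le h(x)+2\ell c_1-\alpha t\qquad(t\ge0).
\]

Choose $t_0$ with $\alpha t_0>2\ell(c_1+\delta)$. Apply Lemma \ref{lem:homotopy} with
$k=r-1$ and $K(x,t)=[x,\gamma(x))(tt_0)$. We get $\|f\|<1$. If $z$ is a cycle of
degree $j<r$, then $z'=\sum_{i\ge0}f^iz$ converges and is a cycle, and
$z=(1-f)z'=\partial Dz'$.
\end{proof}

\subsection{The remaining case}

\begin{lem}\label{lem:mautner}
Suppose that $\xi(a)\le0$ for some unit vector $a\in\fa^+$. Then $U$ acts trivially
on $H_j(\CC^\xi_\bullet)$ for all $j$.
\end{lem}

\begin{proof}
Let $\eta\in\fc$ be the point given by $a$. Since $N$ fixes $\eta$, we have
\[
\rho\bigl([x,\eta)(t)\bigr)=\rho(x)+ta.
\]
In particular, $h$ does not increase along rays to $\eta$. Let $u\in U$, and put
\[
t(x)=\max\Bigl(0,\ \frac{c_u-\theta(\rho(x))}{\theta(a)}\Bigr).
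\]
By (\ref{eq:fixed}), $u$ fixes $[x,\eta)(t(x))$. Hence the formula
\[
K(x,t)=\begin{cases}
[x,\eta)\bigl(2t\cdot t(x)\bigr) & 0\le t\le\frac12\\[2pt]
u\cdot[x,\eta)\bigl((2-2t)\cdot t(x)\bigr) & \frac12\le t\le1
\end{cases}
\]
defines a continuous homotopy from the identity of $X$ to $u$. As $h$ is
$u$-invariant, $h(K(x,t))\le h(x)$. By Lemma \ref{lem:homotopy},
$1-u=\partial D+D\partial$ on $\CC^\xi_\bullet$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unipotent}]
The complex $\CC_\bullet(W)$ can be defined for any finite-dimensional continuous
representation $W$ of $P$, using a $P$-equivariant family of norms. It does not
depend on this family, since $P$ has finitely many orbits of simplices. Using
subspace and quotient norms, we see that $W\mapsto\CC_\bullet(W)$ is exact.

Let $\mathbf{T}_0$ be the maximal $\Q_p$-split subtorus of
$\mathrm{Res}_{F/\Q_p}\mathbf{T}$. Its character group is $X^*(\mathbf{T})$, and it
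gives a weight decomposition $V=\bigoplus_\mu V_\mu$. The group $M$ preserves each
$V_\mu$, and $N$ raises weights. So $V$ has a $P$-stable filtration with graded
pieces $V_\mu$, on which $N$ acts trivially.

Fix $\mu$ and a norm on $V_\mu$. For $\lambda\in X_*(\mathbf{T})$, the element
$\lambda(p)$ acts on $V_\mu$ by $p^{\langle\mu,\lambda\rangle}$. Define a linear
form $\xi$ by
\[
e^{-\xi(\nu(\lambda(p)))}=|p|^{\langle\mu,\lambda\rangle}.
\]
The elements $\lambda(p)$ form a cocompact subgroup of $M$. Therefore, for $b\in P$
and $v\in V_\mu$, the numbers $\|b^{-1}v\|$ and $e^{\xi(\nu(b))}\|v\|$ agree up to a
factor which is bounded above and below. Taking $b=b_\sigma$, we find the same for
$\|v\|_\sigma$ and $e^{h(\sigma)}\|v\|$. This gives an $N$-equivariant isomorphism
\[
\CC_\bullet(V_\mu)\simeq\CC^\xi_\bullet\otimes V_\mu.
\]

By Lemmata \ref{lem:positive} and \ref{lem:mautner}, $u-1$ kills
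$H_j(\CC_\bullet(V_\mu))$ for $j<r$. The filtration has at most $\dim V$ steps, so
the proposition follows from the long exact sequences of homology.
\end{proof}

\section{A Criterion for Vanishing}

In this section we write $\CC_i=\CC_i(V)$. Let $Z_j\subseteq\CC_j$ be the space of
cycles, and put
\[
\overline{H}_j=Z_j\big/\overline{\partial\CC_{j+1}}.
\]
This is a unitary Banach representation of $G$, and $\overline{H}_r=Z(V)$.

\subsection{Continuous Cohomology}

\begin{prop}\label{prop:criterion}
Let $0\le j\le r$, and suppose that there are bounded operators $s_0,\dots,s_{j-1}$
satisfying (\ref{eq:homotopy}) for some $\varepsilon,c>0$. Let $H$ be a cocompact
group over $G$, let $\Pi$ be a Banach representation of $H$ of growth at most
$\varepsilon$, and put $W=\Hom(V,\Pi)$.

$(i)$ We have $H^i(H,W)=0$ for $i<j$.

$(ii)$ If $\Pi$ is unitary, then $H^j(H,W)\simeq\Hom_H(\overline{H}_j,\Pi)$.

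$(iii)$ If $H^\bullet(H_\sigma,W)=0$ for every $\sigma$, then $H^\bullet(H,W)=0$.
\end{prop}

\begin{proof}
The groups $H_\sigma$ act boundedly on $\Pi$. So we can choose an $H$-equivariant
family of norms $\|\cdot\|_\sigma$ on $\Pi$, each defining its topology. When $\Pi$
is unitary, we take them all equal. The growth condition gives a constant $c'$ with
\begin{equation}\label{eq:growth}
\|\cdot\|_\sigma\le c'e^{\varepsilon d(\sigma,\tau)}\|\cdot\|_\tau
\qquad\text{on }\Pi.
\end{equation}
Give $W$ the corresponding family of operator norms.

Let $A^i$ be the space of all maps $\varphi:X_i\to W$, with the product topology.
The group $H$ acts continuously on it. Let $A_b^i$ be the subspace on which
$\|\varphi\|=\sup_\sigma\|\varphi(\sigma)\|_\sigma$ is finite. Both $A^\bullet$ and
$A_b^\bullet$ are complexes under the transpose $\partial^*$ of $\partial$.

Let $D^{a,i}$ be the space of continuous $H$-equivariant maps $H^{a+1}\to A^i$. Let
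$D_b^{a,i}$ be the subspace of maps whose image is a norm-bounded subset of $A_b^i$.
With the homogeneous cochain differential in $a$, and $\partial^*$ in $i$, these are
first quadrant double complexes. We call $D^{a,\bullet}$ a row and $D^{\bullet,i}$ a
column.

A continuous linear map $T:A^i\to A^k$, equivariant or not, induces a map
$\widetilde{T}:D^{a,i}\to D^{a,k}$ by
\[
(\widetilde{T}\Phi)(g_0,\dots,g_a)=g_0\,T\bigl(g_0^{-1}\Phi(g_0,\dots,g_a)\bigr).
\]
This construction respects sums and compositions, and sends $\partial^*$ to
$\partial^*$. It also applies to $D_b$, provided that $T:A_b^i\to A_b^k$ is bounded,
and is continuous for the product topology on bounded sets.

\emph{The rows of $D$.} As $X$ is contractible, its augmented integral chain complex
has a contraction. The transpose is a continuous contraction of
$0\to W\to A^0\to A^1\to\cdots$. By the construction above, the row $D^{a,\bullet}$
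is a resolution of the space of continuous equivariant maps $H^{a+1}\to W$. Hence
the total complex of $D$ computes $H^\bullet(H,W)$.

\emph{The columns.} Evaluate at a finite set of representatives $\sigma$ for
$H\backslash X_i$. This identifies $D^{a,i}$ with the direct sum of the spaces of
continuous $H_\sigma$-equivariant maps $H^{a+1}\to W$. It identifies $D_b^{a,i}$ with
the sum of the subspaces of bounded maps.

Since $H_\sigma$ is open, there is a continuous $H_\sigma$-equivariant retraction
$\beta:H\to H_\sigma$. Pullback by $\beta$ is homotopic to the identity, by the usual
operator
\[
\Psi\longmapsto\Bigl((g_0,\dots,g_a)\mapsto
\sum_{l=0}^a(-1)^l\,\Psi(g_0,\dots,g_l,\beta g_l,\dots,\beta g_a)\Bigr),
\]
which preserves boundedness. So the two columns are homotopy equivalent to the sums of
the complexes of continuous cochains, respectively bounded continuous cochains, of
the groups $H_\sigma$.

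If $H_\sigma$ is compact, these two complexes are equal. Suppose that $H_\sigma$ is
discrete of type $FP_\infty$, and let $W^0$ be the unit ball of $\|\cdot\|_\sigma$.
The bounded cochains compute $H^\bullet(H_\sigma,W^0)[1/p]$. This equals
$H^\bullet(H_\sigma,W)$, because the cohomology of $H_\sigma$ commutes with direct
limits.

Thus the inclusion $D_b\to D$ is a quasi-isomorphism on columns, and these have
cohomology $\bigoplus_\sigma H^\bullet(H_\sigma,W)$. This proves $(iii)$. It also
shows that the total complex of $D_b$ computes $H^\bullet(H,W)$.

\emph{The rows of $D_b$.} For $i<j$ and $\varphi\in A_b^{i+1}$, put
\[
(s_i^*\varphi)(\sigma)=\sum_\tau\varphi(\tau)\circ(s_i)_{\tau\sigma}.
\]
By (\ref{eq:homotopy}) and (\ref{eq:growth}), the term indexed by $\tau$ has
$\sigma$-norm at most $cc'e^{-\varepsilon d(\sigma,\tau)}\|\varphi\|$. So the series
converges, uniformly for $\varphi$ in a bounded set. Hence $s_i^*$ is bounded, and is
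continuous for the product topology on bounded sets. Transposing
(\ref{eq:homotopy}) gives $s_i^*\partial^*+\partial^*s_{i-1}^*=1$ for $i<j$.

It follows that all rows of $D_b$ are exact in degrees less than $j$. This proves
$(i)$, and gives
\begin{equation}\label{eq:edge}
H^j(H,W)\simeq\ker\bigl(H^j(D_b^{0,\bullet})\to H^j(D_b^{1,\bullet})\bigr).
\end{equation}

Now let $\Pi$ be unitary. Then $A_b^i$ is the space of bounded linear maps
$\CC_i\to\Pi$. The operator $\pi=1-s_{j-1}\partial$ is a projection of $\CC_j$ onto
$Z_j$. If $\Phi\in D_b^{a,j}$ and $\partial^*\Phi=0$, then each value of $\Phi$
induces a bounded map $\overline{H}_j\to\Pi$. These maps are all zero if $\Phi$ is in
the image of $\partial^*$. Conversely, if they are all zero, then
$\widetilde{\pi^*}\Phi=0$, so that $\Phi=\partial^*\widetilde{s_{j-1}^*}\Phi$.

For $a=0$, the map $\Phi$ is determined by $\Phi(1)$, which can be any element of
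$A_b^j$. Every bounded map $\psi:\overline{H}_j\to\Pi$ arises from the cocycle
$\Phi(1)=\psi\circ\pi$. Thus $H^j(D_b^{0,\bullet})$ is the space of all such $\psi$.
The image of $\psi$ in $H^j(D_b^{1,\bullet})$ is zero if and only if
$g_1\psi-g_0\psi=0$ for all $g_0,g_1\in H$. Now $(ii)$ follows from (\ref{eq:edge}).
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
Passing to the simply connected cover changes neither $X$ nor the complex. So we
assume that $\mathbf{G}$ is simply connected, keeping the same triangulation and
norms.

By Borel and Harder \cite{BH} and Selberg's lemma, $G$ has a torsion-free discrete
cocompact subgroup $\Gamma$. Let $R$ be the completion of $C[\Gamma]$ for the maximum
norm. Since $\Gamma$ acts freely on the simplices, with finitely many orbits,
$\CC_\bullet$ is a complex of finite free $R$-modules. All $R$-linear maps between
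such modules are bounded.

\emph{Step 1: if $H_i(\CC_\bullet)=0$ for all $i<j$, then there are operators
$s_0,\dots,s_{j-1}$ satisfying (\ref{eq:homotopy}).}

By freeness, there are $R$-linear maps $s_i'$ with
$\partial s_i'+s_{i-1}'\partial=1$ for $i<j$. Approximate them by maps $s_i''$ whose
matrices have entries in $C[\Gamma]$, so closely that
\[
t_i=1-\partial s_i''-s_{i-1}''\partial
\]
has norm at most $1/2$. We have $\partial t_i=t_{i-1}\partial$. Therefore the
$R$-linear maps
\[
s_i=s_i''\sum_{n\ge0}t_i^n
\]
satisfy $\partial s_i+s_{i-1}\partial=(1-t_i)\sum_nt_i^n=1$.

There is $d_0>0$ such that the entries of $s_i''$ and $t_i$ at $(\tau,\sigma)$ vanish
when $d(\sigma,\tau)>d_0$. So only the terms with $(n+1)d_0\ge d(\sigma,\tau)$
contribute to $(s_i)_{\tau\sigma}$. This gives the exponential decay.

We now prove that $H_j(\CC_\bullet)=0$ for $j<r$, by induction on $j$. Assume this in
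all degrees less than $j$. By Step 1, Proposition \ref{prop:criterion} applies.

\emph{Step 2: $G$ acts trivially on $\overline{H}_j$.}

Let $u\in U$ and $n\ge1$. As $U$ is divisible, $u=w^{p^n}$ for some $w\in U$. By
Proposition \ref{prop:unipotent}, on $\overline{H}_j$ we have
\[
u-1=\sum_{1\le i<\dim V}\binom{p^n}{i}(w-1)^i.
\]
Here $\|w-1\|\le1$, and the binomial coefficients tend to $0$ as $n\to\infty$. Hence
$u$ acts trivially.

The kernel of the action of $G$ is therefore a noncentral normal subgroup. For a
simply connected, isotropic, almost simple group over $F$, the only such subgroup is
$G$. This is the simplicity theorem of Tits \cite{Ti1}, together with the
Kneser--Tits property \cite[\S7.2]{PR}.

\emph{Step 3: $\overline{H}_j=0$.}

Let $\mathfrak{g}$ be the Lie algebra of $G$ over $\Q_p$. By Lazard
\cite[V.2.4.10]{La},
\[
H^\bullet(G_\sigma,V^\vee)\simeq H^\bullet(\mathfrak{g},V^\vee)^{G_\sigma}.
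\]
This is zero by Whitehead's theorem, since $\mathfrak{g}$ is semisimple and
$(V^\vee)^{\mathfrak{g}}=0$. Apply parts $(ii)$ and $(iii)$ of Proposition
\ref{prop:criterion}, with $H=G$ and $\Pi=C$. We get $\Hom_G(\overline{H}_j,C)=0$.

By Step 2, $\overline{H}_j$ then has no nonzero continuous linear form. The
Hahn--Banach theorem holds over the discretely valued field $C$, so
$\overline{H}_j=0$.

\emph{Step 4: $H_j(\CC_\bullet)=0$.}

The projection $\pi=1-s_{j-1}\partial$ of $\CC_j$ onto $Z_j$ is $R$-linear. By Step 3,
the image under $\pi$ of each element of an $R$-basis of $\CC_j$ can be approximated
by boundaries. The basis is finite, so there is an $R$-linear map
$s:\CC_j\to\CC_{j+1}$ with $\|\pi-\partial s\|<1$. The restriction of $\partial s$ to
$Z_j$ is then invertible. Hence $Z_j=\partial\CC_{j+1}$.

This completes the induction. Step 1, with $j=r$, gives (\ref{eq:homotopy}).

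\emph{Step 5: $Z(V)\ne0$.}

Otherwise $\CC_\bullet$ is a bounded exact complex of free $R$-modules, hence
contractible. Its base change along the augmentation $R\to C$ is then an exact
complex of finite-dimensional spaces. But its Euler characteristic is
$\dim V\cdot\chi(\Gamma\backslash X)$, which is nonzero by Serre \cite[\S3]{Se}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cohomology}]
By Theorem \ref{thm:complex}, Proposition \ref{prop:criterion} applies with $j=r$.
Since $\overline{H}_r=Z(V)$, the theorem follows from parts $(i)$ and $(ii)$.
\end{proof}

\section{Invariant Norms and Lattices}

\subsection{Extension of norms}

\begin{proof}[Proof of Corollary \ref{cor:extension}]
Let $\psi:E'\to\Pi$ be equivariant, with $\Pi$ unitary. Choose a linear section
$\iota:V\to E$. Then
\[
g\longmapsto\psi\circ(g\iota g^{-1}-\iota)
\]
is a cocycle with values in $\Hom(V,\Pi)$. It is continuous, since $E$ is locally
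algebraic. As $r\ge2$, Theorem \ref{thm:cohomology} shows that it has the form
$g\mapsto gw-w$. The formula $e'+\iota(v)\mapsto\psi(e')+w(v)$ then defines an
equivariant extension of $\psi$. The extension is unique, because
$H^0(G,\Hom(V,\Pi))=0$.

Now let $\Pi$ be the completion of $E'$ for an invariant norm. The kernel of
$E\to\Pi$ meets $E'$ trivially, so it is a finite-dimensional subrepresentation.
Under the hypothesis it is zero, and the norm of $\Pi$ restricts to the required norm
on $E$.
\end{proof}

\subsection{Uniform bounds for torsion}

\begin{proof}[Proof of Corollary \ref{cor:ihara}]
Let $\mathcal{L}_i$ be the $p$-adic completion of
$\bigoplus_{\sigma\in X_i}L_\sigma$. It is a bounded open lattice in $\CC_i(V)$, and
$\mathcal{L}_\bullet$ is a subcomplex. Choose $b\ge0$ with
$p^bs_i\mathcal{L}_i\subseteq\mathcal{L}_{i+1}$ for all $i<r$. Then $p^b$ kills
$H_i(\mathcal{L}_\bullet)$ for $i<r$.

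Let $\Gamma$ be discrete and torsion-free. Then $\bigoplus_{\sigma\in X_i}L_\sigma$ is
a free $\OO_C[\Gamma]$-module. Starting with $t_{-1}=0$, we construct
$\OO_C[\Gamma]$-linear maps $t_i:\mathcal{L}_i\to\mathcal{L}_{i+1}$, for $i<r$, such
that
\[
\partial t_i+p^bt_{i-1}\partial=p^{(i+1)b}.
\]
If $x$ is a basis element in degree $i$, the previous relation shows that
$y=p^{ib}x-t_{i-1}\partial x$ is a cycle. Let $t_ix$ be any element with boundary
$p^by$, and extend by linearity and continuity.

As $B$ is complete, a cocycle $\varphi\in S^i(\Gamma,B)$ extends to $\mathcal{L}_i$.
Then $p^{(i+1)b}\varphi$ is the coboundary of $p^b\varphi\circ t_{i-1}$. So $m=rb$ has
the required property, and it depends neither on $\Gamma$ nor on $B$.

If $B$ has no $p$-torsion, then the $p^n$-torsion of $H^r(S^\bullet(\Gamma,B))$ is a
quotient of $H^{r-1}(S^\bullet(\Gamma,B/p^n))$. Hence it is killed by $p^m$.
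\end{proof}

\subsection{The Steinberg representation}

\begin{proof}[Proof of Corollary \ref{cor:steinberg}]
By Borel and Serre \cite{BoSe}, the compactly supported cohomology of $X$ is zero in
degrees other than $r$, and is $\St$ in degree $r$. So the finitely supported
$V$-valued cochains resolve $V\otimes\St$. Let $\CC^\bullet$ be the completion of this
complex, for the norms $\|\cdot\|_\sigma$.

Apply Theorem \ref{thm:complex} to $V^\vee$, with the dual norms. The estimate in
(\ref{eq:homotopy}) is symmetric in $\sigma$ and $\tau$. So the transposed matrices
$s_i^*$ act on $\CC^\bullet$, and this complex is exact in degrees less than $r$.

The operator $\partial^*s_{r-1}^*$ is a bounded projection of $\CC^r$ onto
$\partial^*\CC^{r-1}$, which is therefore closed. This projection is not the
identity, since its transpose $s_{r-1}\partial$ kills $Z(V^\vee)\neq0$. Thus
\[
\Pi=\CC^r/\partial^*\CC^{r-1}
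\]
is a nonzero unitary Banach representation, resolved by $\CC^\bullet$.

An equivariant map from the finitely supported cochains to a unitary Banach
representation is automatically bounded. Hence $\Pi$ is the universal unitary
completion of $V\otimes\St$. The map $V\otimes\St\to\Pi$ has dense image, so it is
nonzero. Its source is irreducible by \cite{Pr}, so it is injective.
\end{proof}

\begin{thebibliography}{CEGGPS}

\bibitem[AB]{AB} P. Abramenko and K. Brown, \emph{Buildings: theory and
applications}, Graduate Texts in Math. 248, Springer, 2008.

\bibitem[As]{As} E. Assaf, \emph{Existence of invariant norms in $p$-adic
representations of $GL_2(F)$ of large weights}, arXiv preprint, 2017.

\bibitem[BBBS]{BBBS} S. Bader, S. Bader, U. Bader and R. Sauer, \emph{Fixed point
properties and cohomology of Banach representations of arithmetic groups},
arXiv:2609.24951.

\bibitem[BaSa]{BaSa} U. Bader and R. Sauer, \emph{Higher Kazhdan property and unitary
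cohomology of arithmetic groups}, arXiv:2308.06517.

\bibitem[BR]{BR} R. Bieri and B. Renz, \emph{Valuations on free resolutions and higher
geometric invariants of groups}, Comment. Math. Helv. 63 (1988).

\bibitem[BH]{BH} A. Borel and G. Harder, \emph{Existence of discrete cocompact
subgroups of reductive groups over local fields}, J. Reine Angew. Math. 298 (1978).

\bibitem[BoSe]{BoSe} A. Borel and J.-P. Serre, \emph{Cohomologie d'immeubles et de
groupes $S$-arithm\'etiques}, Topology 15 (1976).

\bibitem[Br]{Br} C. Breuil, \emph{Sur quelques repr\'esentations modulaires et
$p$-adiques de $GL_2(\Q_p)$, II}, J. Inst. Math. Jussieu 2 (2003).

\bibitem[BS]{BS} C. Breuil and P. Schneider, \emph{First steps towards $p$-adic
Langlands functoriality}, J. Reine Angew. Math. 610 (2007).

\bibitem[BW]{BW} K.-U. Bux and K. Wortman, \emph{Connectivity properties of horospheres
in Euclidean buildings and applications to finiteness properties of discrete groups},
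Invent. Math. 185 (2011).

\bibitem[CEGGPS]{CEGGPS} A. Caraiani, M. Emerton, T. Gee, D. Geraghty,
V. Pa\v{s}k\={u}nas and S. W. Shin, \emph{Patching and the $p$-adic local Langlands
correspondence}, Camb. J. Math. 4 (2016).

\bibitem[Ca]{Ca} W. Casselman, \emph{On a $p$-adic vanishing theorem of Garland},
Bull. Amer. Math. Soc. 80 (1974).

\bibitem[CW]{CW} W. Casselman and D. Wigner, \emph{Continuous cohomology and a
conjecture of Serre's}, Invent. Math. 25 (1974).

\bibitem[dI]{dI} M. de Ieso, \emph{Existence de normes invariantes pour $GL_2$},
J. Number Theory 133 (2013).

\bibitem[Fu]{Fu} P. Fust, \emph{Continuous group cohomology and Ext-groups},
arXiv:2106.04473.

\bibitem[Ga]{Ga} H. Garland, \emph{$p$-adic curvature and the cohomology of discrete
subgroups of $p$-adic groups}, Ann. of Math. 97 (1973).

\bibitem[Ge]{Ge} L. Gehrmann, \emph{Automorphic $\mathcal{L}$-invariants for reductive
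groups}, arXiv:1912.05209.

\bibitem[GK]{GK} E. Gro{\ss}e-Kl\"onne, \emph{On the universal module of $p$-adic
spherical Hecke algebras}, Amer. J. Math. 136 (2014).

\bibitem[La]{La} M. Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES
26 (1965).

\bibitem[PR]{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number
theory}, Academic Press, 1994.

\bibitem[Pr]{Pr} D. Prasad, \emph{Locally algebraic representations of $p$-adic
groups}, appendix to P. Schneider and J. Teitelbaum, \emph{$U(\mathfrak{g})$-finite
locally analytic representations}, Represent. Theory 5 (2001).

\bibitem[Sc]{Sc} E. Schesler, \emph{The $\Sigma$-invariants of $S$-arithmetic subgroups
of Borel groups}, arXiv:2203.10132.

\bibitem[Se]{Se} J.-P. Serre, \emph{Cohomologie des groupes discrets}, in Prospects in
Mathematics, Ann. of Math. Studies 70, 1971.

\bibitem[So]{So} C. Sorensen, \emph{A proof of the Breuil--Schneider conjecture in the
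indecomposable case}, Ann. of Math. 177 (2013).

\bibitem[Te]{Te} J. Teitelbaum, \emph{Modular representations of $PGL_2$ and
automorphic forms for Shimura curves}, Invent. Math. 113 (1993).

\bibitem[Ti1]{Ti1} J. Tits, \emph{Algebraic and abstract simple groups}, Ann. of Math.
80 (1964).

\bibitem[Ti2]{Ti2} J. Tits, \emph{Reductive groups over local fields}, Proc. Sympos.
Pure Math. 33, Part 1, 1979.

\bibitem[Vi]{Vi} M.-F. Vign\'eras, \emph{A criterion for integral structures and
coefficient systems on the tree of $PGL(2,F)$}, Pure Appl. Math. Q. 4 (2008).

\end{thebibliography}
\end{document}
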